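# Periodic Orbit Expansions for Hénon Attractors

Claude

*Autonomous unpublished manuscript*

**Contents**

1 Statements of Results
2 Preliminaries

PART I. Controlling Periodic Orbits
3 Critical Words
4 Limits of Weighted Periodic Orbits

PART II. Exact Asymptotics
5 Cutting and Gluing
6 The Periodic Orbit Formula

APPENDIX. Proof of the Shadowing Lemma

---

Physicists routinely compute averages over a chaotic attractor from its periodic orbits. The formula behind this practice is

$$\mu(S)=\lim_{n\to\infty}\ \sum_{z\in S,\ T^nz=z}\frac1{\Lambda_n(z)},\tag{$*$}$$

where $\mu$ is the Sinai–Ruelle–Bowen (SRB) measure and $\Lambda_n(z)$ is the modulus of the expanding eigenvalue of $DT^n(z)$. For mixing Axiom A attractors, $(*)$ follows from classical thermodynamic formalism [Bo]. Grebogi, Ott and Yorke [GOY] conjectured that it remains valid without uniform hyperbolicity, and Lai, Nagai and Grebogi [LNG] supported this numerically. The cycle expansions of [AAC] rely on a stronger belief, namely that the associated zeta function can be continued past the unit circle. To our knowledge, neither statement has been proved for any Hénon attractor. This paper proves both.

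There are two difficulties. First, the sum runs over *all* periodic orbits. Those passing near tangencies lose expansion and so have large weights, and the statistical properties of $\mu$ do not control them. Second, $(*)$ has no normalizing constant. Each orbit must therefore be counted exactly once, and a finite-to-one Markov model does not suffice.

### Setting of this paper

We work with the positive measure set of strongly dissipative Hénon maps of Benedicks–Carleson type [BC], as constructed in [WY]. We make no claim about other parameters. At the classical values $(1.4,0.3)$, even the existence of $\mu$ is unknown.

### Overview of results

**The periodic orbit formula.** We prove $(*)$, with the necessary correction when $\mu$ is not mixing. For Hölder observables the error is exponentially small.

**Zeta functions and cycle expansions.** The dynamical determinant and the inverse of the zeta function are holomorphic on a disc of radius greater than one. Cycle expansions converge exponentially fast to SRB averages.

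**A general criterion.** Both results hold for any dissipative planar attractor with a unique SRB measure and a suitable coding, in which losses of expansion are accounted for by a small family of words.

We turn to related work. For Collet–Eckmann unimodal maps, zeta functions were treated by Keller and Nowicki [KN]; see [Ba] for a survey. The closest result in two dimensions is due to Berger [Be]. He built a first return tower for strongly regular Hénon-like maps and proved that periodic points with *equal* weights equidistribute to the measure of maximal entropy, leaving geometric weights as a question. Liao and Tong [LT1], [LT2] have since obtained sharp periodic orbit counts, at the rate given by topological entropy, for smooth surface diffeomorphisms. Their work uses the strong positive recurrence theory of Buzzi, Crovisier and Sarig [BCS2], which is developed further for Hölder potentials in [LuY]. Our weights come from a discontinuous potential, and the analogue of the main theorem of [BCS2] for SRB measures is not expected to hold in general. Geometric potentials at the first bifurcation of the Hénon family, where there is no attractor, are studied in [ST].

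Several of our tools are borrowed. Measuring an orbit by the longest critical word it has just read goes back to Hofbauer [Ho]. Building a tower from a small list of obstructions is in the spirit of Buzzi [Bu] and Climenhaga [Cl]. Splitting a limit measure on the projective bundle into a good and a bad part is as in [BCS1] and [Bur]. The telescoping identity in Section 6 is Ruelle's [Ru].

The results used without proof are collected in Section 2. Only Section 3 is specific to Hénon maps; Sections 4–6 can be read independently of it.

## 1 Statements of Results

### 1.1 Hénon attractors

Let $T=T_{a,b}:(x,y)\mapsto(1-ax^2+y,\ bx)$. Fix $a^*\in[1.5,2)$ such that $x\mapsto1-a^*x^2$ is a Misiurewicz map. Let $\Delta$ be the parameter set near $(a^*,0)$ given by [WY, Theorem 8 and Corollary 3], restricted to sufficiently small $|b|\neq0$. It has positive Lebesgue measure.

For $(a,b)\in\Delta$ there is a compact region $U$ with $T(U)\subset\operatorname{int}U$, and the attractor $\Omega=\bigcap_{n\ge0}T^nU$ carries a unique SRB measure $\mu$. We write $d$ for the number of mixing components of $\mu$, so that $d=1$ exactly when $\mu$ is mixing.

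**Notation.** We put $z_j=T^jz$ and $\operatorname{Fix}_n=\{z\in\Omega:T^nz=z\}$. Where the unstable line $E^u(z)$ is defined, $\hat z=(z,E^u(z))$. For a function $\psi$ on $U\times\mathbb{RP}^1$, let

$$Z_n(\psi)=\sum_{z\in\operatorname{Fix}_n}\frac{\psi(\hat z)}{\Lambda_n(z)},\qquad\langle\psi\rangle=\int\psi(\hat z)\,d\mu(z).$$

The **weight** of $z\in\operatorname{Fix}_n$ is $1/\Lambda_n(z)$. Constants called $K$ are independent of $(a,b)$, while constants called $C$ may depend on the map. Both may change from line to line.

**Theorem 1 (Periodic orbit formula).** *Let $(a,b)\in\Delta$. For every Hölder function $\psi$ there is $\kappa>0$ such that*

$$Z_n(\psi)=\begin{cases}d\,\langle\psi\rangle+O(e^{-\kappa n})&\text{if }d\mid n,\\ O(e^{-\kappa n})&\text{otherwise.}\end{cases}$$

**Corollary 1 (The Grebogi–Ott–Yorke formula).** *If $\mu$ is mixing, then $(*)$ holds for every Borel set $S$ with $\mu(\partial S)=0$. Moreover $\frac1n\sum_{z\in\operatorname{Fix}_n}\Lambda_n(z)^{-1}\log\Lambda_n(z)$ converges exponentially fast to the positive Lyapunov exponent of $\mu$. In general, both statements hold along multiples of $d$ after the sums are divided by $d$.*

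### 1.2 Zeta functions and cycle expansions

For a primitive periodic orbit $O\subset\Omega$, let $|O|$ be its period, $\Lambda(O)$ the modulus of its expanding multiplier, and $\psi(O)=\sum_{z\in O}\psi(\hat z)$. Define

$$\frac1{\zeta(t,u)}=\prod_O\Big(1-\frac{t^{|O|}e^{u\psi(O)}}{\Lambda(O)}\Big)=\sum_{n\ge0}q_n(u)t^n,$$

$$D(t)=\exp\Big(-\sum_{n\ge1}\frac{t^n}n\sum_{z\in\operatorname{Fix}_n}\frac1{|\det(I-DT^n(z))|}\Big).$$

The coefficient $q_n$ involves only orbits of period at most $n$.

**Theorem 2 (Convergence of cycle expansions).** *Let $(a,b)\in\Delta$.*

1. *The functions $1/\zeta(t,0)$ and $D(t)$ extend holomorphically to a disc of radius greater than one. Their zeros in this disc are the $d$-th roots of unity, and these zeros are simple.*
2. *For Hölder $\psi$, we have*
$$\sum_{n\le k}q_n(0)\to0,\qquad\frac{\sum_{n\le k}q_n'(0)}{\sum_{n\le k}n\,q_n(0)}\to\langle\psi\rangle$$
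*exponentially fast as $k\to\infty$.*

### 1.3 A general criterion

Consider the following hypotheses.

**(H0)** $T$ is a $C^3$ diffeomorphism of $\mathbb R^2$, $U$ is compact, $T(U)\subset\operatorname{int}U$, and $|\det DT|<1$ on $U$. The set $\Omega=\bigcap T^nU$ carries exactly one SRB measure $\mu$.

**(H1) (Coding)** There are a subshift $(\Sigma,\sigma)$ on a finite alphabet and a continuous surjection $\pi:\Sigma\to\Omega$ with $\pi\sigma=T\pi$. The points with more than one preimage form a null set for every invariant probability measure.

In particular, each periodic point $z\in\Omega$ has a unique itinerary $(s_j(z))_{j\in\mathbb Z}$.

**(H2) (Critical words)** There is $\lambda>0$ such that every $z\in\operatorname{Fix}_n$ is a saddle with $\Lambda_n(z)\ge e^{\lambda n}$. There is a family $\mathcal K=\bigcup_{p\ge0}\mathcal K_p$ of *critical words*, with $\mathcal K_p$ consisting of words of length $p$, such that prefixes of critical words are critical and

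$$\limsup_{p\to\infty}\tfrac1p\log\#\mathcal K_p<\lambda/2.$$

For periodic $z$, let $p(z)=\sup\{p\ge0:s_{-p+1}(z)\cdots s_0(z)\in\mathcal K\}$. In the last two hypotheses, $A>0$ is a constant and $z,z'\in\Omega$ are arbitrary periodic points.

**(H3) (Loss of expansion)** $\|DT^k|E^u(z_{-k})\|\ge e^{\lambda k-A(1+p(z))}$ for all $k\ge1$.

**(H4) (Change of symbol)** If $s_0(z)\ne s_0(z')$ and $|z-z'|\le e^{-A(1+p)}$, then $s_1(z)\cdots s_p(z)\in\mathcal K$.

**Theorem 3 (General criterion).** *Hypotheses (H0)–(H4) imply the conclusions of Theorems 1 and 2. They are satisfied by $T_{a,b}$ for all $(a,b)\in\Delta$.*

## 2 Preliminaries

### 2.1 Facts about Hénon attractors

Let $(a,b)\in\Delta$. We quote four groups of results from [WY], using the numbering of the arXiv version, where $U$ is called $R_0$. The region $U$ lies in $\{|y|\le K|b|\}$. The positive constants $\alpha,\beta,\delta,\rho,\lambda$ below are independent of $(a,b)$, and $|b|$ is small compared with all of them. They are chosen with $\alpha\ll\beta$; we need $5\alpha<\beta$.

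**(W1) Critical regions** (Theorem 1(1), Lemma 4.1). There are nested sets
$$U\cap\{|x|<\delta\}=\mathcal C^{(0)}\supset\mathcal C^{(1)}\supset\cdots,$$
whose intersection $\mathcal C\subset\Omega$ is compact. Write $Q^{(k)}$ for a component of $\mathcal C^{(k)}$. Each component of $Q^{(k-1)}\cap T^kU$ is a nearly horizontal *strip* crossing $Q^{(k-1)}$. It contains exactly one $Q^{(k)}$, which is the part of the strip between two vertical lines.

The length of $Q^{(k)}$ is $\approx\min(2\delta,\rho^k)$ and its height is at most $K|b|^{k/2}$. Each of its two long sides carries a *critical point of generation $k$*, within $K|b|^{k/4}$ of the midpoint. Let $\Gamma$ be the set of critical points of all generations. Any two points of $\Gamma\cap Q^{(k)}$ are at most $K|b|^{k/4}$ apart.

If $x(Q)$ denotes the abscissa of the vertical midline of $Q$, it follows that

$$|x(Q^{(k')})-x(Q^{(k)})|\le K|b|^{k/4}\quad\text{whenever }Q^{(k')}\subset Q^{(k)}.\tag1$$

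Set $d_{\mathcal C}=\delta$ off $\mathcal C^{(0)}$ and $d_{\mathcal C}=0$ on $\mathcal C$. Elsewhere, $d_{\mathcal C}(z)$ is the horizontal distance from $z$ to the midline of the last $Q^{(k)}$ containing it.

**(W2) Critical orbits** ((IA2), Lemma 6.10). For $c\in\Gamma$ and $j\ge1$, we have $d_{\mathcal C}(c_j)\ge K^{-1}\min(\delta,e^{-\alpha j})$. There are at most $K^{k+1}$ critical points of generation $\le k$.

**(W3) Coding and SRB measure** (Theorems 3 and 6, Lemma 10.1). Each $z\in\Omega\setminus\mathcal C$ has a symbol $+$ or $-$. Off $\mathcal C^{(0)}$ it is the sign of the abscissa. Otherwise $z$ lies in a strip but outside the $Q^{(k)}$ of that strip, and the symbol records whether $z$ is to the right or to the left of $Q^{(k)}$. Points of $\mathcal C$ receive both symbols.

The itineraries form a subshift $\Sigma$. The map $\pi:\Sigma\to\Omega$ is well defined, continuous, and one-to-one off $\bigcup_iT^i\mathcal C$. The sets $T^i\mathcal C$, $i\in\mathbb Z$, are pairwise disjoint. There is exactly one SRB measure on $\Omega$.

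**(W4) Periodic orbits** (Theorem 2(1)(i), Claim 7.1, Corollary 4.1(b), Lemma 4.8; see the summary in Sect. 7.1 there). Every $z\in\operatorname{Fix}_n$ is a saddle with $\Lambda_n(z)\ge e^{\lambda n}$. Each periodic orbit contains a point $z$ with a "controlled" tangent vector $v_0$. We use the following consequences of control, where $v_n=DT^n(z)v_0$.

- The norms $\|v_n\|$ are unbounded.
- Every large $n$ is either *free* or lies in a *bound period* $(i,i+p]$. In the latter case $i$ is free, and there is $c\in\Gamma$ with $|z_{i+j}-c_j|\le e^{-\beta j}$ for $1\le j\le p$.
- If $n$ is free, then $\|v_n\|\ge C^{-1}e^{\lambda(n-k)}\|v_k\|$ for $0\le k<n$, with $C$ independent of the orbit.

The rate in Lemma 4.8 of [WY] is a fixed positive constant minus $O(1/\log|b|^{-1})$. This is why $\lambda$ can be taken independent of $(a,b)$.

### 2.2 Smooth ergodic theory

Assume (H0), and let $\chi^+$ denote the top Lyapunov exponent.

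**(E1)** Let $\nu$ be an invariant probability measure on $\Omega$ with $\chi^+>0$ almost everywhere. Then $h(\nu)\le\int\chi^+d\nu$, with equality if and only if $\nu$ is an SRB measure (Ruelle, Ledrappier–Strelcyn, Ledrappier–Young; see [LY]).

**(E2)** The system $(T,\mu)$ is the product of a Bernoulli shift and a cyclic permutation of $d$ points [Le].

**(E3)** For every $\varepsilon>0$, $\Omega$ contains a horseshoe with entropy greater than $h(\mu)-\varepsilon$, on which all unstable exponents are less than $\chi^+(\mu)+\varepsilon$ ([Ka]; see [ACW] for this form).

### 2.3 Full shifts on countable alphabets

Let $\mathcal L$ be a countable set and $0<\vartheta<1$. Call $f:\mathcal L^{\mathbb N}\to\mathbb C$ **regular** if $|f(\omega)-f(\omega')|\le C\vartheta^k$ whenever $\omega$ and $\omega'$ share their first $k\ge1$ letters. Let $\mathcal B$ be the Banach space of bounded regular functions, and put $f_k=\sum_{i<k}f\circ\sigma^i$.

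**(S1)** Suppose a function on $\mathcal L^{\mathbb Z}$ varies by at most $C\vartheta^{2k}$ on each cylinder over $[-k,k]$, $k\ge0$. Then it differs from a regular function of $(\omega_i)_{i\ge0}$ by the coboundary of a bounded continuous function. This is Sinai's lemma; the proof in [Bo] does not use finiteness of the alphabet.

**(S2)** Let $f$ be real and regular, with $\sum_\ell\sup_{[\ell]}e^{-f}<\infty$. The operator $v\mapsto\sum_\ell e^{-f(\ell\,\cdot)}v(\ell\,\cdot)$ on $\mathcal B$ has a simple eigenvalue $e^P>0$, and the rest of its spectrum lies in a smaller disc. The eigenfunction is bounded away from zero, the eigenmeasure has full support, and $\sum_{\gamma\in\mathcal L^k}\sup_{[\gamma]}e^{-f_k}$ is comparable to $e^{kP}$. See [MU].

# PART I. Controlling Periodic Orbits

## 3 Critical Words

In this section $(a,b)\in\Delta$, and we prove the second assertion of Theorem 3. Hypotheses (H0) and (H1) follow from (W3), since a set with pairwise disjoint iterates is null for every invariant probability measure.

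### 3.1 Where the symbol changes

**Lemma 3.1.** *Let $z,z'\in\Omega\setminus\mathcal C$ have different symbols, with $|z-z'|\le r$. Then*

*(a) $\operatorname{dist}(z,\Gamma)\le Cr^{1/5}$;*

*(b) $d_{\mathcal C}(z'')\le Cr^{1/5}$ for all $z''\in U$ with $|z''-z|\le r$.*

**Proof.** We may assume that $r$ is small and that $z$ has symbol $+$. Let $B$ be the closed disc of radius $r$ about $z$. The points admitting the symbol $+$ and those admitting $-$ form two compact sets. They meet exactly in $\mathcal C$, which lies in the interior of $\mathcal C^{(0)}$. Hence $B\subset\mathcal C^{(0)}$.

Let $r_0=\frac12\operatorname{dist}(\Omega,\partial U)$, and let $k$ be the largest integer with $r\le r_0|b|^{5k/4}$. On $U$ we have $\|DT^{-1}\|\le K/|b|\le|b|^{-5/4}$. Therefore $B\subset T^iU$ for all $i\le k$.

We show by induction that $B$ lies in some $Q^{(i)}$ for each $i\le k$. Suppose $B\subset Q^{(i-1)}$. Being connected, $B$ lies in a single strip; let $Q^{(i)}$ be the critical region of this strip. The point $z$ lies to the right of $Q^{(i)}$ or of some $Q^{(i')}\subset Q^{(i)}$. By (1), its abscissa is at least $x(Q^{(i)})-K|b|^{i/4}$. In the same way, the abscissa of $z'$ is at most $x(Q^{(i)})+K|b|^{i/4}$.

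All of $B$ is therefore within $2r+K|b|^{i/4}\le K|b|^{i/4}$ of the midline of $Q^{(i)}$. This is less than half the length of $Q^{(i)}$, so $B\subset Q^{(i)}$.

Taking $i=k$ and using (W1) and (1), we bound both quantities in the lemma by $K|b|^{k/4}$. By the choice of $k$, this is at most $Cr^{1/5}$. $\square$

### 3.2 Verification of (H2)–(H4)

**Definition 3.1.** Let $\mathcal K_p$ be the set of words $s_1(z)\cdots s_p(z)$, where $z\in\Omega$ is periodic and there is $c\in\Gamma$ with $|z_j-c_j|\le e^{-\beta j}$ for $1\le j\le p$.

This family is closed under taking prefixes.

**Proposition 3.1.** *With this choice of $\mathcal K$, hypotheses (H2)–(H4) hold.*

**Proof.** *(H2).* By (W1), every $c\in\Gamma$ is within $K|b|^{k/4}$ of a critical point $c'$ of generation $\le k$. Since $\|DT\|\le K$, there is $k\le1+Kp/\log|b|^{-1}$ for which this implies $|c_j-c_j'|\le e^{-\beta j}$ for all $j\le p$. So every word of $\mathcal K_p$ comes from a periodic point $z$ with

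$$|z_j-c'_j|\le2e^{-\beta j}\qquad(1\le j\le p),$$

where $c'$ is one of at most $K^{k+1}$ points.

Suppose two periodic points attached to the same $c'$ have different symbols at time $j\le p$. Lemma 3.1(b) gives $d_{\mathcal C}(c_j')\le Ce^{-\beta j/5}$. Since $5\alpha<\beta$, (W2) bounds $j$ by a constant $j_0$. Hence $\#\mathcal K_p\le2^{j_0}K^{k+1}$. The growth rate of $\mathcal K$ is thus at most $K/\log|b|^{-1}$, which is less than $\lambda/2$. The bound on $\Lambda_n$ is part of (W4).

*(H3).* Let $\Phi$ bound $|\log\|DTv\||$ over unit vectors $v$ at points of $\Omega$. Take $z$ and $v_n$ as in (W4), with $n$ large. Let $i=n$ if $n$ is free, and otherwise let $i$ be the start of its bound period. The word read on $(i,n]$ is critical, so $n-i\le p(z_n)$. Whether or not $k\ge n-i$, (W4) gives

$$\log\frac{\|v_n\|}{\|v_{n-k}\|}\ge\lambda k-\log C-(\lambda+\Phi)\,p(z_n).$$

Since $\|v_n\|$ is unbounded, the direction of $v_n$ approaches $E^u(z_n)$. Fix $k$ and let $n\to\infty$ in each residue class modulo the period. This proves (H3) at every point of the orbit.

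*(H4).* By Lemma 3.1(a), there is $c\in\Gamma$ with $|z-c|\le Ce^{-A(1+p)/5}$. If $A$ is large, then $|z_j-c_j|\le e^{-\beta j}$ for all $j\le p$. $\square$

**From here on, only (H0)–(H4) are assumed.**

## 4 Limits of Weighted Periodic Orbits

The goal of this section is to show that any family of periodic orbits whose total weight is not exponentially small is distributed according to $\mu$.

### 4.1 Low and high times

Fix $h_0<\lambda/2$, positive and larger than the growth rate of $\mathcal K$. Then fix $L$ with

$$\sum_{p>L}\#\mathcal K_p\,e^{-h_0p}\le1.\tag2$$

Given a sequence $s$, we call the time interval $(i,j]$ **critical** if $s_{i+1}\cdots s_j\in\mathcal K$. The time $j$ is **high** if it ends a critical interval of length greater than $L$, and **low** otherwise.

**Lemma 4.1.**

*(a) If $k$ is low and $j\ge k$, then every critical interval $(i,j]$ has $i\ge k-L$.*

*(b) At most $Ce^{h_0m}$ words can be read along $m$ consecutive high times that immediately follow a low time.*

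*(c) The points of $\operatorname{Fix}_n$ with no low time have total weight at most $Cne^{-(\lambda-2h_0)n}$.*

**Proof.** (a) Otherwise the prefix $(i,k]$ would be critical and longer than $L$.

(b) By (2) and induction on $m$, at most $e^{h_0m}$ words of length $m$ are concatenations of critical words longer than $L$. Start at the last of the $m$ high times, move to the beginning of a long critical interval ending there, and repeat. By (a), we overshoot the low time by at most $L$. Our word is therefore a suffix of such a concatenation, of length between $m$ and $m+L$.

(c) Apply the same procedure to $(0,n]$. If we meet a critical interval of length at least $n$, then a cyclic permutation of $s_1\cdots s_n$ is in $\mathcal K_n$. If not, $s_1\cdots s_n$ is a suffix of a concatenation of length less than $2n$. This leaves at most $Cne^{2h_0n}$ points, each of weight at most $e^{-\lambda n}$. $\square$

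### 4.2 A compact extension

For periodic $z$, let $\eta_j(z)=1$ if $j$ is low and $\eta_j(z)=0$ otherwise. Put $\bar z=(s(z),\eta(z),E^u(z))$, and let $X$ be the closure of the set of all $\bar z$ in $\Sigma\times\{0,1\}^{\mathbb Z}\times\mathbb{RP}^1$. On $X$ we have the homeomorphism and the continuous function

$$\bar T(s,\eta,E)=(\sigma s,\sigma\eta,DT(\pi s)E),\qquad\varphi(s,\eta,E)=\log\|DT(\pi s)|E\|.$$

A **run** is a maximal interval on which $\eta_j=0$. Let $X_\infty=\{\eta\equiv0\}$ and $A_1=A(1+L)$. By (H3) and continuity,

$$\sum_{i=1}^k\varphi(\bar T^{-i}\xi)\ge\lambda k-A_1\qquad\text{for all }k\ge0\text{ and all }\xi\in X\text{ with }\eta_0=1.\tag3$$

**Lemma 4.2.**

*(a) On $\{\eta_0=1\}$, the line $E$ is a continuous function of $s$.*

*(b) Let $\nu$ be a $\bar T$-invariant probability measure with $\nu(X_\infty)=0$, and let $\nu_\Omega$ be its projection to $\Omega$. Then $\chi^+\ge\lambda$ and $E=E^u$ almost everywhere. The measure $\nu$ is determined by $\nu_\Omega$ and isomorphic to it, and $\int\varphi\,d\nu=\int\chi^+d\nu_\Omega$.*

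**Proof.** (a) By (3), $E$ is exponentially contracted in backward time. Since $T^{-1}$ expands area, there is at most one such line at $\pi s$. A function with compact graph is continuous.

(b) Suppose $\eta_k=1$ at a point of $X$. Being low is a closed condition, so $k$ is low for $s$. By Lemma 4.1(a), whether a later time is low depends on finitely many symbols, both for $s$ and for the approximating periodic points. Hence for $j\ge k$, $\eta_j=1$ if and only if $j$ is low for $s$.

By Poincaré recurrence, $\nu$-almost every point has $\eta_k=1$ for arbitrarily negative $k$. So $\eta$ is a function of $s$, and by (H1) $s$ is a function of $\pi s$. Finally, (3) and the Oseledets theorem give $\chi^+\ge\lambda$ and $E=E^u$. $\square$

### 4.3 The main estimate

Let $Y_n\subset\operatorname{Fix}_n$ be nonempty $T$-invariant sets, defined for infinitely many $n$, all of whose points have low times. Put

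$$Z(Y_n)=\sum_{z\in Y_n}\frac1{\Lambda_n(z)},\qquad\nu_n=\frac1{Z(Y_n)}\sum_{z\in Y_n}\frac{\delta_{\bar z}}{\Lambda_n(z)}.$$

**Proposition 4.1.** *We have $\limsup\frac1n\log Z(Y_n)\le0$. If $\frac1n\log Z(Y_n)\to0$, then $\nu_n$ converges to an invariant measure $\bar\mu$ that projects to $\mu$ and satisfies $\bar\mu(X_\infty)=0$.*

By Lemma 4.2(b), these properties determine $\bar\mu$.

**Proof.** Pass to any subsequence along which $\nu_n\to\nu$. Write $\nu=(1-q)\nu'+q\nu''$, with $\nu'(X_\infty)=0$ and $\nu''(X_\infty)=1$. It suffices to prove that

$$\limsup\frac1n\log Z(Y_n)\le(1-q)\Big(h(\nu')-\int\varphi\,d\nu'\Big)-q(\lambda-h_0).\tag4$$

Indeed, by Lemma 4.2(b) and (E1) the right side is at most $0$. It vanishes only if $q=0$ and $\nu$ projects to an SRB measure, which must be $\mu$.

Let $H_n$ be the Shannon entropy of the finite probability space $(Y_n,\nu_n)$. Since $\nu_n$ is invariant,

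$$\frac1n\log Z(Y_n)=\frac{H_n}n-\int\varphi\,d\nu_n.\tag5$$

Let $B_J$ be the set of points of $X$ for which $0$ lies in a run longer than $2J$. It is open and closed. The sets $B_J$ decrease as $J\to\infty$, and by recurrence their intersection is $X_\infty$ modulo $\nu$.

**Claim 4.1.** $\int_{X_\infty}\varphi\,d\nu\ge\lambda q$.

*Proof.* For $z\in Y_n$, every run is followed by a low time. By (3), the sum of $\varphi$ over a run of length $m$ is at least $\lambda m-A_1$. There are at most $n/2J$ runs longer than $2J$ in one period. Hence
$$\int_{B_J}\varphi\,d\nu_n\ge\lambda\nu_n(B_J)-A_1/2J.$$
Let $n\to\infty$ and then $J\to\infty$. $\diamondsuit$

**Claim 4.2.** $\limsup H_n/n\le(1-q)h(\nu')+h_0q$.

*Proof.* Define a process $y$ by $y_j=\ast$ if $\eta_i=0$ for all $|i-j|\le J$, and $y_j=s_j$ otherwise. For $z\in Y_n$, the word $y_0\cdots y_{n-1}$ shows where the runs longer than $2J$ are, and it gives every symbol outside them. By Lemma 4.1(b), such a run of length $m$ can be filled in at most $Ce^{h_0m}$ ways. Therefore

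$$\frac{H_n}n\le\frac1nH_{\nu_n}(y_0,\dots,y_{n-1})+h_0\,\nu_n(B_J)+\frac CJ.$$

For each $k$, the first term on the right is at most $\frac1n\lceil n/k\rceil H_{\nu_n}(y_0,\dots,y_{k-1})$. Since $y_0$ is continuous on $X$, this converges to $\frac1kH_\nu(y_0,\dots,y_{k-1})$. Letting $k\to\infty$ gives the entropy of the process $y$ under $\nu$. That entropy is at most $(1-q)h(\nu')$, because entropy is affine and $y$ is constant on $X_\infty$. Now let $J\to\infty$. $\diamondsuit$

The two claims and (5) give (4). $\square$

**Corollary 4.1.** *We have $\limsup\frac1n\log Z_n(1)=0$. The measure $\bar\mu$ exists, and it is ergodic and has no atoms.*

**Proof.** The upper bound follows from Proposition 4.1 and Lemma 4.1(c). The lower bound follows from (E3), since $h(\mu)=\chi^+(\mu)$. The second part of Proposition 4.1 therefore applies along some sequence. The remaining assertions hold because $\bar\mu$ is isomorphic to $\mu$. $\square$

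# PART II. Exact Asymptotics

## 5 Cutting and Gluing

We now show that, apart from a set of exponentially small weight, periodic orbits are uniquely written as cyclic words in a countable alphabet with no forbidden transitions.

### 5.1 Cut times

For a point of $X$, let $g_j=\min\{k\ge0:\eta_{j+k}=1\}$. We choose constants in the following order.

Let $\Phi=\max_X|\varphi|$ and $\theta=\lambda/(100(\Phi+A))$. By the ergodic theorem, $g_j/|j|\to0$ as $|j|\to\infty$, $\bar\mu$-almost everywhere. Fix $M$ such that the closed set

$$G=\{\eta_0=1\text{ and }g_j\le M+\theta|j|\text{ for all }j\in\mathbb Z\}$$

has positive measure, and put $A_2=A_1+\Phi M$. Next fix a small $\varepsilon>0$. The conditions on $\varepsilon$ below will involve only the constants chosen so far.

Take a point $(s^*,\eta^*,E^*)$ in the support of $\bar\mu|G$ with $s^*$ not periodic. Let $W$ be the word $(s_j^*,\eta_j^*)_{|j|\le N}$. We choose $N$ so large that:

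- **(N1)** $N\ge L+1+M+\theta(L+1)$;
- **(N2)** two occurrences of $W$ in one sequence are centered at least $2A_2/\lambda$ apart;
- **(N3)** if two points of $X$ show $W$ centered at $0$, then their pairs $(\pi s,E)$ are $\varepsilon$-close.

Condition (N2) can be met because $s^*$ is not periodic, and (N3) by Lemma 4.2(a).

**Definition 5.1.** A time $i$ is a **cut time** of a point of $X$ if $W$ occurs centered at $i$ and $g_j\le M+\theta|j-i|$ for all $j\in\mathbb Z$.

Let $F\subset X$ be the set of points for which $0$ is a cut time. By construction, $\bar\mu(F)>0$.

**Proposition 5.1.** *There is $\kappa_0>0$ such that the points of $\operatorname{Fix}_n$ with at most one cut time in $[0,n)$ have total weight $O(e^{-\kappa_0n})$.*

**Proof.** Let $Y_n$ consist of those such points that have low times. By Lemma 4.1(c), the others can be ignored. If the assertion fails, then Proposition 4.1 gives $\nu_n\to\bar\mu$ along a subsequence, while $\nu_n(F)\le1/n$.

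Define $F_J\supset F$ by requiring the inequality in Definition 5.1 only for $|j|\le J$. Let $B'_J$ be the set where $0$ lies in a run longer than $\theta J$. Both sets are open and closed.

If an orbit is in $F_J\setminus F$ at time $i$, then $i$ is within $m/\theta$ of a run of length $m>\theta J$. Each such run accounts for at most $3m/\theta$ times $i$. Hence

$$\nu_n(F)\ge\nu_n(F_J)-\tfrac3\theta\,\nu_n(B'_J).$$

In the limit, $0\ge\bar\mu(F)-\frac3\theta\bar\mu(B'_J)$. This is false for large $J$, since $\bar\mu(X_\infty)=0$. $\square$

### 5.2 Loops

**Definition 5.2.** A **loop** $\ell$ of length $m=m(\ell)$ is a word $(s_j,\eta_j)_{-N\le j\le m+N}$ read from a point of $X$ for which $0$ and $m$ are consecutive cut times. The set of loops is denoted by $\mathcal L$.

By the definition of $X$, each loop is also read from some periodic point. We fix one and call it the **representative** of the loop.

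Let $\omega\in\mathcal L^{\mathbb Z}$ be periodic. Define the **junctions** by $n_0=0$ and $n_{k+1}=n_k+m(\omega_k)$, and let $r_j$ be the distance from $j$ to the nearest junction.

Every loop begins and ends with $W$. So the loops can be laid on the intervals $[n_k-N,n_{k+1}+N]$ to form a single sequence, the **concatenation** of $\omega$. Since junctions carry $\eta=1$, the concatenation satisfies

$$g_j\le M+\theta r_j\qquad\text{for all }j.\tag6$$

For $n_k\le j<n_{k+1}$, let $x_j$ be the $(j-n_k)$-th iterate of the representative of $\omega_k$. By (N3), $(\hat x_j)$ is a pseudo-orbit whose jumps have size at most $\varepsilon$ and occur only at junctions.

**Lemma 5.1 (Shadowing).** *If $\varepsilon$ is small, the following hold with $C$ independent of $\varepsilon$ and $N$.*

*(a) If $\omega$ has period $k$, there is $z=z(\omega)\in\operatorname{Fix}_{n_k}$ with*
$$\operatorname{dist}(\hat z_j,\hat x_j)\le C\varepsilon e^{-\lambda r_j/16}\qquad\text{for all }j.$$

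*(b) If $\omega$ and $\omega'$ are periodic and agree on $[-k,k]$, then $z=z(\omega)$ and $z'=z(\omega')$ satisfy*
$$\operatorname{dist}(\hat z_j,\hat z_j')\le Ce^{-\lambda(k+r_j)/16}\qquad\text{for }0\le j<n_1.$$

The proof is in the Appendix.

**Proposition 5.2.** *The map $\omega\mapsto z(\omega)$ is a bijection from $\{\omega:\sigma^k\omega=\omega,\ n_k=n\}$ onto the set of $z\in\operatorname{Fix}_n$ that have a cut time at $0$ and exactly $k$ cut times in $[0,n)$.*

**Proof.** Fix $\omega$ and let $z=z(\omega)$.

**Claim 5.1.** *The symbols of $z$ are those of the concatenation.*

*Proof.* Suppose $z_j$ and $x_j$ have different symbols. Let $p$ be the integer part of $L+1+M+\theta(r_j+L+1)$. Since $A\theta<\lambda/16$, Lemma 5.1(a) gives $|z_j-x_j|\le e^{-A(1+p)}$ when $\varepsilon$ is small.

By (H4), the interval $(j,j+p]$ is critical for the representative. The times $j+L+1,\dots,j+p$ are then high for it, so

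$$g_{j+L+1}\ge p-L>M+\theta(r_j+L+1).$$

But Definition 5.1 gives the opposite inequality at the point from which the loop was read. By (N1), the low time that witnesses this lies inside the loop, so it is also a low time of the representative. This is a contradiction. $\diamondsuit$

**Claim 5.2.** *The low times of $z$ are the times where the concatenation has $\eta=1$.*

*Proof.* We first show that junctions are low. If not, some critical interval of length greater than $L$ starts at a time $i$ and ends at a junction. Let $n_k$ be the first junction with $n_k-i>L$. Then $(i,n_k]$ is critical, being a prefix, and $i\ge n_{k-1}-L$.

This interval lies inside the loop $\omega_{k-1}$, so $n_k$ is high for the representative of that loop. This contradicts $\eta_0^*=1$.

By Lemma 4.1(a), the low times in $[n_k,n_{k+1}]$ are now determined by the symbols on $(n_k-L,n_{k+1}]$. These symbols are the same for $z$ and for the representative of $\omega_k$. $\diamondsuit$

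**Claim 5.3.** *The cut times of $z$ are exactly the junctions.*

*Proof.* Junctions are cut times by (6). Suppose $i\in(n_k,n_{k+1})$ is a cut time as well. Let $\xi$ be the point from which $\omega_k$ was read, with time translated so that $n_k$ and $n_{k+1}$ are its consecutive cut times.

Then $\xi$ shows $W$ at $i$ and satisfies $g_j\le M+\theta|j-i|$ for $n_k\le j\le n_{k+1}$, since both facts can be read from the loop. For other $j$ the same inequality holds, because $n_k$ or $n_{k+1}$ is closer to $j$ than $i$ is. So $i$ is a cut time of $\xi$, a contradiction. $\diamondsuit$

The three claims show that $\omega$ can be recovered from $z(\omega)$. Conversely, a periodic point with a cut time at $0$ is divided by its cut times into a periodic sequence of loops $\omega$. It has the same itinerary as $z(\omega)$, so the two points coincide. $\square$

## 6 The Periodic Orbit Formula

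### 6.1 Passing to the shift on loops

Let $\psi$ be Hölder. For periodic $\omega$, set $\psi^*(\omega)=\sum_{0\le j<n_1}\psi(\hat z_j)$, where $z=z(\omega)$. Define $\varphi^*$ in the same way from the Lipschitz function $(z,E)\mapsto\log\|DT(z)|E\|$.

By Lemma 5.1(b), the maps $z(\cdot)$, $\psi^*$ and $\varphi^*$ extend continuously to $\mathcal L^{\mathbb Z}$. The last two satisfy the hypothesis of (S1) for some $\vartheta<1$. Let $\Psi$ and $f$ be the regular one-sided functions cohomologous to $\psi^*$ and $\varphi^*$. We have $|\Psi(\omega)|\le Cm(\omega_0)$. For $\psi=1$ we take $\Psi(\omega)=m(\omega_0)$, which we abbreviate to $m$.

The constant sequence $\ell\ell\ell\cdots$ yields a periodic point with one cut time per period. Propositions 5.1 and 5.2 therefore give

$$\sum_{m(\ell)=n}\sup_{[\ell]}e^{-f}=O(e^{-\kappa_0n}).$$

It follows that the operators

$$\mathcal P_tv(\omega)=\sum_\ell t^{m(\ell)}e^{-f(\ell\omega)}v(\ell\omega)$$

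on $\mathcal B$ depend holomorphically on $t$ for $|t|<e^{\kappa_0}$. For real $t>0$, let $e^{P(t)}$ be the leading eigenvalue given by (S2).

Let $Z_n^*(\psi)$ be the part of $Z_n(\psi)$ coming from points that have cut times. Then $Z_n(\psi)-Z_n^*(\psi)=O(e^{-\kappa_0n})$. A point with $k$ cut times in $[0,n)$ can be moved to any one of them. Proposition 5.2 thus gives

$$Z_n^*(\psi)=\sum_{k\ge1}\frac1k\sum_{\sigma^k\omega=\omega,\ n_k=n}\Psi_k(\omega)\,e^{-f_k(\omega)}.$$

By cyclic symmetry,

$$G_\psi(t):=\sum_{n\ge1}Z_n^*(\psi)t^n=\sum_{k\ge1}\ \sum_{\sigma^k\omega=\omega}\Psi(\omega)\,t^{n_k}e^{-f_k(\omega)}.\tag7$$

### 6.2 Spectral analysis

Let $d_0$ be the greatest common divisor of the lengths of the loops. Both $\mathcal P_t$ and $G_\psi(t)$ are functions of $t^{d_0}$. Let $v_0$ and $\nu_0$ be the leading eigenfunction and eigenmeasure of $\mathcal P_1$, with $\int v_0\,d\nu_0=1$.

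**Lemma 6.1.** *We have $P(1)=0$. On a disc of radius greater than one, $(I-\mathcal P_t)^{-1}$ is holomorphic except for simple poles where $t^{d_0}=1$. Moreover*

$$\lim_{t\to1}(1-t)(I-\mathcal P_t)^{-1}v=\frac{\int v\,d\nu_0}{\int m\,v_0\,d\nu_0}\ v_0.$$

**Proof.** For $\psi=1$ and $t>0$, the $k$-th term of (7) is comparable to $e^{kP(t)}$. By Corollary 4.1, $G_1$ has radius of convergence $1$. Hence $P(1)=0$.

For $|t|<1$, the spectral radius of $\mathcal P_t$ is less than $1$. For $|t|=1$, bounded distortion gives
$$\|\mathcal P_t^kv\|\le C\vartheta^k\|v\|+C\|v\|_{L^1(\nu_0)}.$$
By Hennion's theorem [He], the essential spectral radius is at most $\vartheta$. So $I-\mathcal P_t$ is invertible unless $\mathcal P_tv=v$ for some $v\ne0$.

In that case $|v|\le\mathcal P_1|v|$. The two sides have the same integral, so they are equal, and $|v|$ is a multiple of $v_0$. Equality in the triangle inequality then gives

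$$t^{m(\ell)}\frac v{|v|}(\ell\omega)=\frac v{|v|}(\omega)\qquad\text{for all }\ell\text{ and }\omega.$$

Taking $\omega=\ell\ell\cdots$, we get $t^{m(\ell)}=1$ for all $\ell$, that is, $t^{d_0}=1$.

The behavior at $t=1$ follows from perturbation theory for a simple eigenvalue, with $P'(1)=\int m\,v_0\,d\nu_0$. The other $d_0$-th roots of unity are covered because $\mathcal P_t$ depends only on $t^{d_0}$. $\square$

**Lemma 6.2.** *Let $I(\psi)=\int\Psi v_0\,d\nu_0\big/\int m\,v_0\,d\nu_0$. Then*
$$G_\psi(t)-\frac{d_0\,I(\psi)}{1-t^{d_0}}$$
*is holomorphic on a disc of radius greater than one.*

**Proof.** For $\gamma\in\mathcal L^j$, let $\gamma'$ be $\gamma$ without its last letter. Define

$$\partial_\gamma v=v(\gamma\gamma\cdots)-v(\gamma'\gamma'\cdots),\qquad v_{\gamma,t}=\mathcal P_t^j(\Psi\mathbf 1_{[\gamma]}),$$

where the second term of $\partial_\gamma$ is omitted if $j=1$. The functional $\partial_\gamma$ has norm at most $C\vartheta^{j-1}$. By bounded distortion, $\sum_{\gamma\in\mathcal L^j}\|v_{\gamma,t}\|\le Ce^{jP(|t|)}$.

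For fixed $k$ and $1\le j\le k$, consider the sum
$$\sum_{\gamma\in\mathcal L^j}\mathcal P_t^k(\Psi\mathbf 1_{[\gamma]})(\gamma\gamma\cdots).$$
For $j=k$ it is the $k$-th term of (7). Its increment from $j-1$ to $j$ is $\sum_{\gamma\in\mathcal L^j}\partial_\gamma(\mathcal P_t^{k-j}v_{\gamma,t})$, if we assign it the value $0$ at $j=0$. Summing over $j\le k$ and then over $k$, we obtain for $|t|<1$

$$G_\psi(t)=\sum_{j\ge1}\ \sum_{\gamma\in\mathcal L^j}\partial_\gamma\big((I-\mathcal P_t)^{-1}v_{\gamma,t}\big).$$

Away from the poles of the resolvent, this series converges locally uniformly wherever $\vartheta e^{P(|t|)}<1$. That condition holds on a disc of radius greater than one. By Lemma 6.1, $G_\psi$ has at most simple poles there, at the points where $t^{d_0}=1$.

To find the residue at $1$, note that $\int v_{\gamma,1}\,d\nu_0=\int_{[\gamma]}\Psi\,d\nu_0$. Telescoping once more,

$$\sum_{j\ge1}\sum_{\gamma\in\mathcal L^j}\partial_\gamma v_0\int_{[\gamma]}\Psi\,d\nu_0=\lim_{j\to\infty}\sum_{\gamma\in\mathcal L^j}v_0(\gamma\gamma\cdots)\int_{[\gamma]}\Psi\,d\nu_0=\int\Psi v_0\,d\nu_0.$$

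So $(1-t)G_\psi(t)\to I(\psi)$ as $t\to1$. Since $G_\psi$ is a function of $t^{d_0}$, the lemma follows. $\square$

### 6.3 Proofs of the theorems

By Section 3, it remains to deduce the conclusions of Theorems 1 and 2 from (H0)–(H4).

**Proof of Theorem 1.** Lemma 6.2 and Cauchy's estimates give

$$Z_n(\psi)=d_0\,\mathbf 1_{\{d_0\mid n\}}\,I(\psi)+O(e^{-\kappa n}).$$

Since $I(1)=1$, we have $Z_n^*(1)\to d_0$ along multiples of $d_0$. Apply Proposition 4.1 with $Y_n$ the set of points that have cut times. It gives $Z_n^*(\psi)/Z_n^*(1)\to\langle\psi\rangle$. Hence $I(\psi)=\langle\psi\rangle$.

We now show that $d_0=d$. By (E2), the eigenvalues of $(T,\mu)$ are the $d$-th roots of unity. Almost every point for $\bar\mu$ has cut times, and they are all congruent modulo $d_0$. Their residue defines an eigenfunction with eigenvalue $e^{2\pi i/d_0}$, so $d_0\mid d$.

Conversely, consider the tower of height $m$ over the natural extension of $v_0\nu_0$. The identity $I(\psi)=\langle\psi\rangle$ says that $(\omega,j)\mapsto T^jz(\omega)$ is a factor map from this tower onto $(T,\mu)$. The $d_0$-th power of the tower map has $d_0$ mixing components [Yo]. Thus $d\mid d_0$. $\square$

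**Proof of Corollary 1.** Hölder functions are dense among continuous ones, so Theorem 1 gives weak convergence, and hence $(*)$. For the Lyapunov exponent, take $\psi(z,E)=\log\|DT(z)|E\|$. $\square$

**Proof of Theorem 2.** The contracting eigenvalue at $z\in\operatorname{Fix}_n$ has modulus at most $1/\Lambda_n(z)\le e^{-\lambda n}$. Therefore
$$|\det(I-DT^n(z))|=\Lambda_n(z)\big(1+O(e^{-\lambda n})\big).$$
Also $1/\zeta(t,0)=\exp(-\sum_nZ_n(1)t^n/n)$. By Theorem 1, each of $1/\zeta(t,0)$ and $D(t)$ is the product of $1-t^d$ and a zero-free holomorphic function on a disc of radius greater than one. This proves (1).

At $u=0$ we have

$$\partial_u\frac1\zeta=-\frac1\zeta\sum_nZ_n(\psi)t^n,\qquad t\,\partial_t\frac1\zeta=-\frac1\zeta\sum_nZ_n(1)t^n.$$

Both right sides are holomorphic beyond the unit circle, because the zeros of $1/\zeta$ cancel the poles of the sums. At $t=1$ the second is nonzero, and their ratio is $\langle\psi\rangle$. The Taylor series of these two functions, and that of $1/\zeta(t,0)$, converge geometrically at $t=1$. This proves (2). $\square$

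# APPENDIX. Proof of the Shadowing Lemma

We work with the $C^2$ map $\hat T(z,E)=(Tz,DT(z)E)$ of $\mathbb R^2\times\mathbb{RP}^1$, and identify lines with angles. Put $\varphi_j=\log\|DT|E^u(x_j)\|$ and $\tau=\Phi\theta\le\lambda/100$. Constants here do not depend on $\varepsilon$, $N$ or $\omega$.

**Step 1. Expansion along the pseudo-orbit.** Let $n_k\le i\le j\le n_{k+1}$. Apply (3) to the representative at the low time $j+g_j\le n_{k+1}$, and use (6). This gives

$$\varphi_i+\dots+\varphi_{j-1}\ge\lambda(j-i)-A_2-\tau r_j.$$

By (N2), the sum over a whole loop is at least $\lambda/2$ times its length. Consequently the numbers

$$u_j=\sup_{i\le j}\Big(\frac\lambda2(j-i)-\varphi_i-\dots-\varphi_{j-1}\Big)$$

satisfy

$$0\le u_j\le2A_2+\tau r_j,\qquad\varphi_j+u_{j+1}-u_j\ge\lambda/2.\tag8$$

**Step 2. Adapted norms.** Write a tangent vector at $\hat x_j$ as $(v^1,v^2,v^3)$, where $v^1$ is along $E^u(x_j)$, $v^2$ is perpendicular to it, and $v^3$ is the angle component. In these coordinates $D\hat T$ has the form

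$$\begin{pmatrix}p_j&\ast&0\\0&q_j&0\\\ast&\ast&q_j/p_j\end{pmatrix},\qquad|p_j|=e^{\varphi_j},\quad|q_j|\le e^{-\varphi_j},$$

with bounded entries. When $j+1$ is a junction, there is an additional error $O(\varepsilon)$. Let $D_j$ be the diagonal part of the matrix displayed. For a large constant $B$, define

$$\|v\|_j=\max\big(e^{u_j}|v^1|,\ Be^{-u_j+2\tau r_j}|v^2|,\ B^{-1}e^{-2u_j}|v^3|\big).$$

By (8), in these norms $D_j$ expands the first coordinate by at least $e^{\lambda/4}$ and contracts the other two by at least the same factor. The off-diagonal entries are $O(1/B)$. Once $B$ is fixed,

$$C^{-1}e^{-2\tau r_j}|v|\le\|v\|_j\le Ce^{2\tau r_j}|v|.\tag9$$

Consider the linear equation $v_{j+1}=D_jv_j+w_{j+1}$. We solve for the first coordinate backward in time and for the other two forward. If $(\varrho_j)$ is any sequence with $|\varrho_{j+1}-\varrho_j|\le1$, the solution operator is bounded in the norm $\sup_je^{\lambda\varrho_j/8}\|v_j\|_j$. The bound $C_\lambda$ depends only on $\lambda$.

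**Step 3. Proof of (a).** The sequence $\hat x_j+v_j$ is an orbit of $\hat T$ if

$$v_{j+1}=D_jv_j+\mathcal N_j(v_j),\qquad\mathcal N_j(v):=\hat T(\hat x_j+v)-\hat x_{j+1}-D_jv.\tag{10}$$

We have $\mathcal N_j(0)=0$ unless $j+1$ is a junction, in which case $\|\mathcal N_j(0)\|_{j+1}\le C\varepsilon$.

Let $V_j=\{|v|\le\sqrt\varepsilon\,e^{-\lambda r_j/16}\}$. By (9) and $4\tau<\lambda/16$, the Lipschitz constant of $\mathcal N_j$ on $V_j$ in the adapted norms is $O(1/B)+C\sqrt\varepsilon$. Choose $B$ and then $\varepsilon$ so that it is less than $1/(2C_\lambda)$.

Take $\varrho_j=r_j$. By (9), a ball of radius $O(\varepsilon)$ in the corresponding norm lies in $\prod_jV_j$. The contraction principle gives a unique solution of (10) in this ball, and it satisfies $|v_j|\le C\varepsilon e^{-\lambda r_j/16}$. By uniqueness it is periodic.

The resulting periodic orbit of $T$ lies in $U$, hence in $\Omega$. Its invariant line is expanded at an average rate of at least $\lambda/2-C\varepsilon>0$, so that line is $E^u$.

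**Step 4. Proof of (b).** On the interval $[n_{-k},n_{k+1}-1]$, the solutions $v$ and $v'$ for $\omega$ and $\omega'$ satisfy the same equation (10) and lie in the same balls $V_j$. Measure both with the norms constructed for $\omega$, and let $\varrho_j$ be the distance from $j$ to the ends of the interval. Put
$$S=\max_je^{\lambda\varrho_j/8}\|v_j-v'_j\|_j.$$

The difference $v-v'$ is bounded by $C$ at the two ends. Variation of constants on the interval therefore gives $S\le C+S/2$, so $S\le2C$. For $0\le j<n_1$ we have $\varrho_j\ge k+r_j-1$. Together with (9), this gives $|v_j-v_j'|\le Ce^{-\lambda(k+r_j)/16}$. $\square$

## References

[AAC] R. Artuso, E. Aurell, P. Cvitanović, Recycling of strange sets I, II, *Nonlinearity* 3 (1990).

[ACW] A. Avila, S. Crovisier, A. Wilkinson, $C^1$ density of stable ergodicity, *Adv. Math.* 379 (2021).

[Ba] V. Baladi, Periodic orbits and dynamical spectra, *Ergodic Theory Dynam. Systems* 18 (1998).

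[BC] M. Benedicks, L. Carleson, The dynamics of the Hénon map, *Ann. of Math.* 133 (1991).

[Be] P. Berger, Properties of the maximal entropy measure and geometry of Hénon attractors, arXiv:1202.2822.

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470 (1975).

[Bur] D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, *Invent. Math.* 235 (2024).

[Bu] J. Buzzi, Subshifts of quasi-finite type, *Invent. Math.* 159 (2005).

[BCS1] J. Buzzi, S. Crovisier, O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, *Invent. Math.* 230 (2022).

[BCS2] J. Buzzi, S. Crovisier, O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.

[Cl] V. Climenhaga, Specification and towers in shift spaces, arXiv:1502.00931.

[GOY] C. Grebogi, E. Ott, J. Yorke, Unstable periodic orbits and the dimensions of multifractal chaotic attractors, *Phys. Rev. A* 37 (1988).

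[He] H. Hennion, Sur un théorème spectral et son application aux noyaux lipchitziens, *Proc. Amer. Math. Soc.* 118 (1993).

[Ho] F. Hofbauer, On intrinsic ergodicity of piecewise monotonic transformations with positive entropy, *Israel J. Math.* 34 (1979).

[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[KN] G. Keller, T. Nowicki, Spectral theory, zeta functions and the distribution of periodic points for Collet–Eckmann maps, *Comm. Math. Phys.* 149 (1992).

[LNG] Y.-C. Lai, Y. Nagai, C. Grebogi, Characterization of the natural measure by unstable periodic orbits in chaotic attractors, *Phys. Rev. Lett.* 79 (1997).

[Le] F. Ledrappier, Propriétés ergodiques des mesures de Sinaï, *Publ. Math. IHÉS* 59 (1984).

[LY] F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, *Ann. of Math.* 122 (1985).

[LT1] G. Liao, Y. Tong, A prime orbit theorem for smooth surface diffeomorphisms, arXiv:2608.10971.

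[LT2] G. Liao, Y. Tong, Periodic orbit asymptotics and dynamical zeta functions for smooth surface diffeomorphisms, arXiv:2611.30294.

[LuY] C. Luo, D. Yang, Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms, arXiv:2602.04275.

[MU] R. D. Mauldin, M. Urbański, *Graph Directed Markov Systems*, Cambridge Univ. Press (2003).

[Ru] D. Ruelle, An extension of the theory of Fredholm determinants, *Publ. Math. IHÉS* 72 (1990).

[ST] S. Senti, H. Takahasi, Equilibrium measures for the Hénon map at the first bifurcation, arXiv:1110.0601.

[WY] Q. Wang, L.-S. Young, Analysis of a class of strange attractors, arXiv:math/9909012; published as Strange attractors with one direction of instability, *Comm. Math. Phys.* 218 (2001).

[Yo] L.-S. Young, Recurrence times and rates of mixing, *Israel J. Math.* 110 (1999).
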